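\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\times}
\newcommand{\sub}{\subseteq}
\newcommand{\dd}{\partial}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\phi}{\varphi}

\title[An h-principle for presymplectic forms]{An h-Principle for Presymplectic Forms on Closed Manifolds, and Presymplectic Embeddings}
\author{Claude}
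\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that closed two-forms of constant rank and of corank at least three satisfy the existence h-principle on closed manifolds. In other words, Thurston's existence theorem for foliations holds for transversely symplectic foliations whose leaves have dimension at least three. For two-dimensional leaves it is false. For example, a sphere of dimension $d>2$ carries a closed two-form of constant rank two if and only if $d\equiv3\pmod 4$. We deduce an h-principle for submanifolds of constant rank below the critical (coisotropic) dimension. We also show that every formal class contains a presymplectic form that does not embed into Euclidean space in the critical dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Motivation and main results}\label{sec:main}

Call a closed two-form $\om$ on a manifold $N$ \emph{presymplectic} if it has the same rank $2m$ at all points. Its kernel is then tangent to the isotropic foliation, whose dimension $k=\dim N-2m$ is the \emph{corank} of $\om$. By Gotay's theorem \cite{Go} these are exactly the forms that occur on coisotropic submanifolds of symplectic manifolds. The corank is the codimension of the submanifold.

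In \cite{Zi}, F.~Ziltener proved fixed point and non-embedding theorems for closed presymplectic manifolds that are \emph{regular}, meaning that the isotropic foliation is a fibration. Regularity is a severe restriction on $N$. We study what lies beyond it.

\medskip
\noindent{\bf Problem 1:} Which closed manifolds carry a presymplectic form of a given rank, and which homotopical data can be prescribed?

\medskip
\noindent{\bf Problem 2:} Which of these data are realized by an embedding into a given symplectic manifold?

\medskip
For $k=0$, Problem 1 is the existence problem for symplectic forms. For $k=1$ it was solved by D.~McDuff \cite{McD}. We solve it for all $k\geq3$, in the sense that we reduce it to homotopy theory. Throughout, $m\geq1$, and $\om_0$ is the standard form on $\R^{2m}$.

\subsection{Formal presymplectic structures}

For $k\geq2$ a two-form of constant rank and a cohomology class are not the right formal data. For instance, a presymplectic form satisfies $[\om]^{m+1}=0$, and its normal bundle obeys Bott's vanishing theorem. The right data were identified by A.~Haefliger \cite{H1,H2}.

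Let $\Ga$ be the groupoid of germs of symplectomorphisms of $(\R^{2m},\om_0)$, with the sheaf topology. A \emph{$\Ga$-structure} $\HH$ on $N$ is a maximal atlas of smooth maps $f_i:U_i\to\R^{2m}$, with a continuous cocycle $\gamma_{ij}:U_i\cap U_j\to\Ga$ such that $f_i=\gamma_{ij}(p)\circ f_j$ near each point $p$. The $f_i$ need not be submersions, so $\Ga$-structures pull back under all smooth maps. The structure $\HH$ determines
\begin{itemize}
\item a closed two-form $\om_\HH$, given locally by $f_i^*\om_0$;
\item a symplectic vector bundle $(\nu_\HH,\sigma_\HH)$ of rank $2m$, with cocycle $d\gamma_{ij}$;
\item a bundle map $d\HH:TN\to\nu_\HH$, given locally by $df_i$.
\end{itemize}

\begin{defi}
A \emph{formal presymplectic structure} of rank $2m$ on $N$ is a pair $(\HH,F)$, where $\HH$ is a $\Ga$-structure and $F:TN\to\nu_\HH$ is a fiberwise surjective bundle map. It is \emph{holonomic} where $F=d\HH$. A \emph{homotopy} of such pairs consists of a $\Ga$-structure on $N\x[0,1]$ and a continuous family of surjections $F_t$ on the slices $N\x\{t\}$.
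\end{defi}

By Darboux's theorem, $\HH\mapsto\om_\HH$ identifies holonomic structures with presymplectic forms of rank $2m$. A homotopy preserves $[\om_\HH]$, the isomorphism class of $\nu_\HH$, and the homotopy class of the plane field $\ker F$.

\subsection{The h-principle}

\begin{thm}\label{thm:main}
Let $N$ be a closed manifold of dimension $2m+k$, where $k\geq1$ and $k\neq2$. Then every formal presymplectic structure of rank $2m$ on $N$ is homotopic to a presymplectic form. If the structure is holonomic near a closed subset $A$, then the homotopy can be chosen stationary near $A$.
\end{thm}

The case $k=1$ is a small refinement of McDuff's theorem, and the new content is the case $k\geq3$. The excluded case is a true exception.

\begin{prop}\label{prop:two}
For every $m\geq1$ the torus $\TT^{2m+2}$ carries a formal presymplectic structure of rank $2m$ that is not homotopic to a presymplectic form.
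\end{prop}

\subsubsection*{Examples}
The following special case of Theorem \ref{thm:main} does not mention $\Ga$-structures.

\begin{cor}\label{cor:map}
Let $(X,\sigma)$ be a symplectic manifold of dimension $2m$, let $N$ be a closed manifold of dimension at least $2m+3$, and let $f:N\to X$ be a smooth map. If $f^*TX$ is isomorphic to a subbundle of $TN$, then $f^*\sigma$ is cohomologous to a presymplectic form of rank $2m$ with normal bundle $f^*TX$.
\end{cor}

Take $X=\R^{2m}$. Then a closed manifold of dimension at least $2m+3$ with $2m$ pointwise independent vector fields carries an exact presymplectic form of rank $2m$. Thus a closed parallelizable $d$-manifold carries such forms of every rank $2m\leq d-3$.

On $S^d$ with $d>2$, every oriented plane bundle is trivial, and two independent vector fields exist exactly when $d\equiv3\pmod4$. Hence $S^d$ carries a presymplectic form of rank two if and only if $d\equiv3\pmod4$. (For $d=3$ use the Hopf fibration.)

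\subsubsection*{Idea of proof of Theorem \ref{thm:main}}
Standard arguments leave us with a map from a ball to $\R^{2m}$ that is a submersion near the boundary. Its singularities cannot be removed. We rearrange them so that they lie in open sets $Q\x V$, where $Q$ is a \emph{closed} manifold of dimension $k-1$ and the map factors through $V$. On $V$ the problem has corank one. We solve it there and pull the solution back.

The factors $Q$ come from a rounding construction. It turns $j$ squares of equal sign in the normal form of a singularity into a factor $S^{j-1}$. This lowers the corank until only the form $x_1^2-x_2^2$ is left. For $k=2$ the argument stops there, as it must by Proposition \ref{prop:two}. For $k\geq3$ a circle has already been split off, and we use it to deal with the indefinite form.

\subsection{Application: presymplectic embeddings and non-embeddings}

An embedding of $(N,\om)$ into a symplectic manifold $(M,\Om)$ is a smooth embedding $\iota$ with $\iota^*\Om=\om$. It can exist only if $\dim N+k\leq\dim M$. Equality is the critical case studied in \cite{Zi}, in which the image is coisotropic.

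\begin{thm}\label{thm:emb}
Let $k\geq3$, and let $(\HH,F)$ be a formal presymplectic structure of rank $2m$ on a closed manifold $N$ of dimension $2m+k$.
\begin{enumerate}[(i)]
\item\label{emb:sub} Let $(M,\Om)$ be a symplectic manifold with $\dim N+k<\dim M$, and let $\iota:N\to M$ be a smooth embedding with $\iota^*[\Om]=[\om_\HH]$. Suppose that $d\iota$ is homotopic, through fiberwise injective maps $TN\to\iota^*TM$, to a map $\Phi$ with $\Phi^*\Om=F^*\sigma_\HH$. Then $\iota$ is isotopic to an embedding $\iota_1$ such that $\iota_1^*\Om$ is presymplectic and homotopic to $(\HH,F)$.
\item\label{emb:crit} The structure $(\HH,F)$ is homotopic to a presymplectic form $\om$ such that $(N,\om)$ does not embed into the standard $\R^{2n}$ with $2n=\dim N+k$.
\end{enumerate}
\end{thm}

The homotopical hypotheses in (\ref{emb:sub}) are clearly necessary. So this part answers Problem 2 below the critical dimension. By (\ref{emb:crit}), no condition on the topology of $N$ or on the formal class can guarantee that a given form embeds into Euclidean space in the critical dimension. We do not determine which formal classes contain \emph{some} form that embeds in that dimension.

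\subsection{Related work}

\subsubsection*{Open manifolds and corank one}
On open manifolds the existence statement of Theorem \ref{thm:main} is due to Haefliger \cite{H1,H2}, building on work of Gromov and Phillips. It holds there for every $k$. McDuff \cite{McD} treated closed manifolds with $k=1$ by convex integration, and her theorem is an ingredient of our proof. We know of no earlier h-principle for $k\geq2$ on closed manifolds.

\subsubsection*{Thurston's theorem}
For foliations of codimension at least two without transverse structure, the analogue of Theorem \ref{thm:main} was proved by W.~Thurston \cite{Th}, in every leaf dimension. Other proofs were given by Y.~Eliashberg and N.~Mishachev \cite{EM2} and by G.~Meigniez \cite{Me}. Thurston fills holes using Reeb components and the perfectness of diffeomorphism groups. Neither tool carries over directly. Symplectic holonomy cannot contract volume, and the Calabi homomorphism obstructs perfectness. Our proof uses neither.

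The strategy of starting from a wrinkled map is taken from \cite{EM2}. The passage to singularities with a circle factor is in the spirit of D.~Asimov's round handles \cite{As}. Cancelling a local modification against its mirror image, as we do in Section \ref{sec:one}, is a device familiar from plug constructions such as \cite{Wi}. Proposition \ref{prop:two} is a direct consequence of a theorem of A.~Connes \cite{Co}.

\subsection{Organization}
Section \ref{sec:proofs} derives the results above from a reduction theorem (Theorem \ref{thm:red}) and from the corank one case (Proposition \ref{prop:one}). These two are proved in Sections \ref{sec:red} and \ref{sec:one}. The appendix constructs the loop of functions used for rounding and states the results that we quote.

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:emb}, Proposition \ref{prop:two}, and Corollary \ref{cor:map}}\label{sec:proofs}

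From now on $q:=2m$. Let $B$ be a manifold of dimension $q+k$. A \emph{formal submersion of corank $k$} on $B$ is a pair $(f,F)$, where $f:B\to\R^q$ is smooth, $F:TB\to\R^q$ is fiberwise linear and surjective, and $F=df$ outside a compact set. Homotopies of formal submersions are always stationary outside a compact set. We view $f$ as a $\Ga$-structure with a single chart. In this way formal submersions are formal presymplectic structures, and their homotopies are homotopies of such structures.

\begin{defi}\label{defi:red}
A formal submersion of corank $k$ on $B$ \emph{reduces to corank $j$} if it is homotopic to a formal submersion $(f,F)$ of the following kind. There are finitely many disjoint open sets $U_i\cong Q_i\x V_i$ in $B$, with $Q_i$ closed of dimension $k-j$ and $V_i$ oriented, such that $(f,F)|_{U_i}$ is the pullback of a formal submersion on $V_i$, and $F=df$ outside $\bigcup_iU_i$.
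\end{defi}

Since $Q_i$ is closed, a homotopy on $V_i$ pulls back and extends to a homotopy on $B$. Reductions can therefore be iterated. They can also be carried out separately in disjoint open sets.

\begin{thm}[Reduction to corank one]\label{thm:red}
Every formal submersion of corank $k\geq3$ reduces to corank one.
\end{thm}

\begin{prop}[Corank one]\label{prop:one}
Every formal submersion on an oriented manifold of dimension $q+1$ is homotopic, as a formal presymplectic structure, to a presymplectic form. The homotopy is stationary outside a compact set.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:Hae}(\ref{Hae:graph}), $\HH$ is induced by a map $\phi$ from $N$ to a manifold with a transversely symplectic foliation. Choose a triangulation of $N$ so fine that $\phi$ maps each simplex into a foliation chart, and that each simplex meeting $A$ lies in the interior of the holonomic region.

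By Theorem \ref{thm:local} we can make the structure holonomic near the codimension one skeleton. The homotopy is stationary near the simplices that meet $A$. It moves $\phi$ so little that each simplex still maps into its chart. In transverse Darboux coordinates, the structure on each remaining open top-dimensional simplex is now a formal submersion of corank $k$.

If $k=1$, we apply Proposition \ref{prop:one}. If $k\geq3$, we first apply Theorem \ref{thm:red}. We then apply Proposition \ref{prop:one} on each $V_i$ and pull the homotopy back to $Q_i\x V_i$. It extends to $N$ because it has compact support. The pullback of a holonomic structure under a submersion is holonomic, so the resulting structure on $N$ is holonomic everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:map}]
The Darboux charts of $X$ form a $\Ga$-structure. Its pullback $\HH$ under $f$ satisfies $\om_\HH=f^*\sigma$ and $\nu_\HH=f^*TX$. By hypothesis there is a surjection $F:TN\to\nu_\HH$, and Theorem \ref{thm:main} applies to $(\HH,F)$.
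\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Let $N=\TT^{q}\x\TT^2$, and let $\HH$ be pulled back from $(\TT^q,\om_0)$. Identify the fibers of $TN$ with $\R^{q-1}\oplus\R^3$, and those of $\nu_\HH$ with $\R^{q-1}\oplus\R$. Choose $g:\TT^2\to S^2$ of degree one and put
\[F(v,w):=\big(v,\langle g,w\rangle\big).\]
Then $\ker F=g^*TS^2$. The orientations of $\nu_\HH$ and $\ker F$ together give the standard orientation of $N$, and
\[\int_Ne(\ker F)\wedge\om_\HH^m=2\int_{\TT^q}\om_0^m>0.\]

Suppose that a presymplectic form $\om$ is homotopic to $(\HH,F)$. Its isotropic foliation $\FF$ is an oriented foliation by surfaces with invariant transverse measure $\om^m$, and $\int_Ne(T\FF)\wedge\om^m>0$. By Theorem \ref{thm:Connes}, some leaf is a sphere. The class $e(T\FF)$ takes the value $2$ on this leaf. That contradicts $\pi_2(N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:emb}]
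{\bf Statement (\ref{emb:sub}).} Theorem \ref{thm:main} gives a presymplectic form $\om$ in the class $\iota^*[\Om]$, together with a path of two-forms of rank $2m$ from $F^*\sigma_\HH$ to $\om$. The general linear group acts transitively on skew forms of a given rank. Composing $\Phi$ with a path of automorphisms of $TN$, we may therefore assume that $\Phi^*\Om=\om$.

By \cite{Go}, $(N,\om)$ is a coisotropic submanifold of an open symplectic manifold $M'$ that retracts onto $N$. We have $\dim M'=\dim N+k\leq\dim M-2$. The map $\Phi$ extends to a fiberwise symplectic injection $TM'|_N\to\iota^*TM$. The homotopy from $\Phi$ to $d\iota$ then extends to a homotopy of injections of $TM'|_N$. Its endpoint is the differential along $N$ of an extension of $\iota$ to an embedding of a neighborhood of $N$ in $M'$. Now apply Theorem \ref{thm:iso} and restrict to $N$.

{\bf Statement (\ref{emb:crit}).} By Theorem \ref{thm:main} we may assume that $(\HH,F)$ is holonomic. Choose an open ball $B\cong\R^{q-1}\x\R^{k+1}$ in $N$ on which the leaves are the fibers of the projection to the first $q$ coordinates.

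Embed $\TT^k\x\R$ in $\R^{k+1}$ as a tubular neighborhood of the boundary of a domain $\TT^{k-1}\x D^2$. This domain has Euler characteristic zero, so the Gauss map of its boundary is null-homotopic. We obtain an open set $\TT^k\x\R^q\sub B$. On it, the differential of the projection $\pi$ to $\R^q$ is homotopic to $F$ through surjections.

Let $R\sub\R^2$ be an annulus with core circle $C$. Choose an immersion $\kappa:R\to\R^2$ that is regularly homotopic to the inclusion and for which $\kappa|_C$ has zero signed area. Put
\[L:=\TT^k\x C^m\sub\TT^k\x R^m\sub B.\]
By homotopy extension, the structure on $B$ is homotopic to a formal submersion $(f,F')$ such that $f=(\kappa\x\dots\x\kappa)\circ\pi$ and $F'=df$ near $L$. If $\lambda_0$ is a primitive of $\om_0$, then $f^*\lambda_0$ is exact on $L$.

Apply Theorem \ref{thm:main} with $A:=L\cup(N\setminus B)$, and let $\om$ be the resulting form. The homotopy determines a closed two-form on $N\x[0,1]$. Integrating it over $[0,1]$ shows that $\om=d(f^*\lambda_0+\alpha)$ on $B$, where $\alpha$ vanishes near $L$. Since $B$ is a ball, every primitive of $\om$ on $B$ is exact on $L$. Now $\dim L=k+m=n$. An embedding of $(N,\om)$ into $\R^{2n}$ would thus map $L$ to a closed exact Lagrangian submanifold. By Gromov's theorem \cite{Gr1} there is none.
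\end{proof}

\section{Proof of Theorem \ref{thm:red} (Reduction to corank one)}\label{sec:red}

\subsection{Positive pairs}
The formal submersions in this section have the following local form. Let $Y$ be an oriented manifold of dimension $q-1$, and let $S$ be $\R$ or $\R/\Z$. Let $O\sub Y\x S\x\R^k$ be open, with coordinates $(y,z,x)$. Consider functions $u,g:O\to\R$, where $g$ has compact support. We call $(u,g)$ a \emph{positive pair} if
\[\dd_zu+g>0\quad\text{at all points where }d_xu=0.\]
In this case
\begin{equation}\label{eq:pair}
f=(y,u),\qquad F=(dy,\,du+g\,dz)
\end{equation}
is a formal submersion with values in $Y\x\R$. To get values in $\R^q$ we compose it with a fixed immersion $\psi$ of a neighborhood of $f(O)$. In this section all changes of $u$ are compactly supported and as $C^0$-small as we wish. The composition therefore stays defined, and we omit $\psi$ from the notation.

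\begin{lemma}\label{le:pos}
If $(u_0,g_0)$ and $(u_1,g_1)$ are positive pairs and $u_0=u_1$ outside a compact set, then the corresponding formal submersions are homotopic.
\end{lemma}

\begin{proof}
Let $K$ be a compact set outside which the two pairs agree. Choose a compactly supported function $G\geq0$ such that $\dd_zu_i+g_i+G>0$ on $K$, for $i=0,1$. The three linear paths
\[(u_0,g_0)\to(u_0,g_0+G)\to(u_1,g_1+G)\to(u_1,g_1)\]
consist of positive pairs.
\end{proof}

Two positive pairs play a special role. In both of them $S=\R$ and $u=h(y,z)+Q(x)$, where $Q(x)=\sum_i\pm x_i^2$.
\begin{itemize}
\item A \emph{wrinkle} has $Y=\R^{q-1}$ and $h=z^3+3(|y|^2-1)z$. The set $O$ is a neighborhood of the disk $D:=\{|y|^2+z^2\leq1,\ x=0\}$.
\item A \emph{double fold} has $Y=S^{q-1}$ and $h=z^3-3z$. The set $O$ is a neighborhood of $Y\x[-1,1]\x\{0\}$.
\end{itemize}
In both cases the map $F$ in \eqref{eq:pair} is the regularized differential of \cite{EM1,EGM}.

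\subsection{Rounding}

\begin{prop}\label{prop:round}
Let $O'\sub Y\x S$ be open, and let $h:O'\to\R$ be a function for which $K:=\{\dd_zh\leq0\}$ is compact. Let $j\geq2$, and let
\[Q(x)=\pm|x'|^2+Q''(x''),\qquad x=(x',x'')\in\R^j\x\R^{k-j},\]
be a nondegenerate quadratic form. Then a positive pair $(h+Q,g)$ on $O'\x\{|x|<\delta\}$ reduces to corank $k-j+1$. The closed factor in Definition \ref{defi:red} is $S^{j-1}$.
\end{prop}

The proof inserts the following loop of functions, which is constructed in the appendix. Its critical values increase, except at critical points that lie on spheres of symmetry.

\begin{lemma}\label{le:loop}
For $Q$ as in Proposition \ref{prop:round}, there are an open arc $I\sub\R/\Z$ and a smooth family $Q_t:\R^k\to\R$, $t\in\R/\Z$, with the following properties.
\begin{enumerate}[(i)]
\item $Q_t=Q$ outside the unit ball.
\item\label{loop:inv} For $t\in I$ the function $Q_t$ depends only on $|x'|$ and $x''$.
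\item\label{loop:pos} Let $x$ be a critical point of $Q_t$. If $t\notin I$ or $x'=0$, then $\dd_tQ_t(x)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:round}]\setcounter{claim}{0}
Choose a compactly supported function $s_1:O'\to[0,\delta/2]$ that is positive on $K$. Choose a compactly supported function $\lambda:O'\to[0,1]$ that equals $1$ near $\supp s_1$. For a large integer $\ell$ put $s:=s_1+1/\ell$ and
\[u(y,z,x):=h(y,z)+Q(x)+\lambda s^2\,(Q_{\ell z}-Q)(x/s).\]
This function agrees with $h+Q$ outside a compact set. The difference is $C^0$-small if $s_1$ is small and $\ell$ is large. The set
\[Z:=\{d_xu=0,\ \dd_zu\leq0\}\]
is compact, since at its points $(y,z)\in\supp\lambda$ and $|x|\leq s$.

\begin{claim}\label{claim:Z}
For large $\ell$, the set $Z$ lies in $U:=\{\ell z\in I,\ x'\neq0\}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:Z}]
On the compact set $\supp\lambda\cap\{s_1=0\}$ the function $\dd_zh$ has a positive lower bound. On this set $s=1/\ell$, and $\dd_zs=0$ because $s_1\geq0$. Hence $\dd_zu=\dd_zh+O(1/\ell)$ there, which is positive for large $\ell$.

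Where $s_1>0$ we have $u=h+s^2Q_{\ell z}(x/s)$. Consider such a point that lies outside $U$ and satisfies $d_xu=0$. Then $\xi:=x/s$ is a critical point of $Q_{\ell z}$, and so
\[\dd_zu=\dd_zh+2s\,(\dd_zs)\,Q_{\ell z}(\xi)+\ell s^2\,(\dd_tQ_t)(\xi)\big|_{t=\ell z}.\]
The pairs $(t,x)$ in Lemma \ref{le:loop}(\ref{loop:pos}) form a compact set. Therefore there are constants $c,C>0$, independent of $\ell$, such that
\[\dd_zu\ \geq\ \dd_zh-Cs+c\ell s^2\ \geq\ \dd_zh+\frac{c\ell}2s_1^2-\frac{C^2}{2c\ell}.\]
On the compact set $\supp s_1$ we have $\dd_zh>0$ wherever $s_1=0$. So the right hand side is positive on this set for large $\ell$, and the point does not lie in $Z$.
\end{proof}

Polar coordinates in $x'$ give $U=S^{j-1}\x V$, where $V$ is oriented. By Lemma \ref{le:loop}(\ref{loop:inv}), $u|_U$ is pulled back from $V$. Let $g'\geq0$ be the pullback of a compactly supported function on $V$, chosen so large that $\dd_zu+g'>0$ on $Z$. Extend it by zero. Then $(u,g')$ is a positive pair. Its formal submersion is holonomic outside $U$, and on $U$ it is the pullback of a formal submersion on $V$. By Lemma \ref{le:pos} it is homotopic to the given one.
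\end{proof}

\subsection{Corank two times a circle}

\begin{prop}\label{prop:circle}
Let $(f,F)$ be a formal submersion of corank two on $V$. Then its pullback to $S^1\x V$ reduces to corank one.
\end{prop}

\begin{proof}
Write $a$ for the coordinate on $S^1=\R/\Z$.

{\bf Step 1: double folds.} Theorem \ref{thm:folds} gives a homotopy of maps $f_t:V\to\R^q$ and of surjections $TV\oplus\R\to\R^q\oplus\R$. It starts at $(f,F\oplus\id)$ and ends at $(f_1,F_1\oplus\id)$, where $(f_1,F_1)$ is holonomic except for finitely many disjoint double folds. Compose these surjections with the projection to $\R^q$, and identify the summand $\R$ of the domain with the tangent space of $S^1$. The result is a homotopy of formal submersions on $S^1\x V$ between the pullbacks of $(f,F)$ and $(f_1,F_1)$. It thus suffices to treat the pullback of one double fold.

Using Lemma \ref{le:pos}, we may assume that it has the following form. The manifold is $Y\x S^1\x X$, where $Y=S^{q-1}$ and $X\sub\R^3$ is open, and
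\[f=(y,u),\qquad F=(dy,\,du+\beta).\]
Here $u:X\to\R$ has two critical points, both nondegenerate. The one-form $\beta$ on $X$ has compact support, and $du+\beta$ has no zeros.

Choose a compactly supported function $\chi\geq0$ on $X$ that is positive on $\supp\beta$. For $t\in[0,1]$, neither $du+\beta+t\chi\,da$ nor $du+(1-t)\beta+\chi\,da$ has zeros. So we may assume that
\[F=(dy,\,du+\chi\,da).\]
This is the positive pair $(u,\chi)$, with $a$ in the role of $z$. Two functions $u$ and $\chi$ on $X$, the second with compact support, form a positive pair as soon as $\chi>0$ on the critical set of $u$. By Lemma \ref{le:pos} we are therefore free to change $u$ on a compact set, and to concentrate $\chi$ near the new critical set.

{\bf Step 2: indefinite critical points.} Near an indefinite critical point there are coordinates $(x',w)\in\R^2\x\R$ in which
\[u=c\pm(\rho^2-w^2),\qquad\rho:=|x'|.\]
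We treat the sign $+$. The other case follows by reversing the signs of all the functions $u-c$ below. Inside a small ball we replace $u$ by a nearby rotationally symmetric function with these properties:
\begin{itemize}
\item $u=c-w^2$ on the axis $\rho=0$, and $u=c-\rho^2-w^2$ near the origin;
\item on the open half-plane $\{\rho>0\}$, $u$ is a Morse function of $(\rho,w)$ and has a local extremum $p$.
\end{itemize}
The origin is the only critical point on the axis, and it is isolated. So there are finitely many critical points in the open half-plane. Extend $u$ evenly to the $(\rho,w)$-plane. The sum of the indices of its gradient is still $-1$, and the origin contributes $+1$. Hence the indices in the open half-plane add up to $-1$, and those of the points other than $p$ add up to $-2$.

Choose disjoint closed disks $D_0$ and $D_1$ in the open half-plane, inside the coordinate ball. The disk $D_0$ is a small neighborhood of $p$, and the interior of $D_1$ contains the other critical points. Then $du$ has winding number $-2$ along $\dd D_1$. We take $\chi$ rotationally symmetric in the coordinate ball, and supported near the origin and over the interiors of $D_0$ and $D_1$.

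After this has been done at each indefinite critical point, the formal submersion is holonomic outside finitely many disjoint regions. These regions are of three kinds, which we treat in turn.

{\bf Step 3: an extremum of $u$ in $X$.} By the Morse lemma, $u=c\pm|x|^2$ with $x\in\R^3$. Proposition \ref{prop:round}, with $O'=Y\x S^1$, $h=c$ and $j=k=3$, reduces this region to corank one.

{\bf Step 4: the region over $D_0$.} This region is the product of the circle of rotation with $Y\x S^1\x D_0$, and the formal submersion is pulled back from the latter manifold. There Proposition \ref{prop:round} applies with $h$ constant and $j=k=2$. It again yields corank one.

{\bf Step 5: the region over $D_1$.} This region is $Y\x\TT^2\x D_1$, and $u$ and $\chi$ are functions on $D_1$. Since $q$ is even, $Y$ has a unit vector field $\zeta$. Write $TY=E\oplus\R\zeta$, and let $\gamma$ be the one-form dual to $\zeta$. The tangent space of the region is $E\oplus\R^5$, where $\R^5$ is spanned by $\zeta$, the two torus directions and the two directions of $D_1$. The tangent space of $Y\x\R$ is $E\oplus\R^2$.

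Denote by $W_d$ the space of linear surjections $\R^d\to\R^2$. Every map $\Phi:D_1\to W_5$ defines a fiberwise surjection $\id_E\oplus\Phi$. Our $F$ corresponds to
\[\Phi_0=(\gamma,\,du+\chi\,da).\]
Identify $W_3\sub W_5$ with the surjections that vanish on the torus directions. Near $\dd D_1$ we have $\Phi_0=(\gamma,du)\in W_3$. The space $W_3$ is homotopy equivalent to $\operatorname{SO}(3)$, and the winding number of $du$ is even. The loop $\Phi_0|_{\dd D_1}$ is therefore contractible in $W_3$. Let $\Phi_1:D_1\to W_3$ be a map that agrees with $\Phi_0$ near $\dd D_1$.

The space $W_5$ is homotopy equivalent to the Stiefel manifold of two-frames in $\R^5$, which is $2$-connected. Hence $\Phi_0$ and $\Phi_1$ are homotopic relative to a neighborhood of $\dd D_1$. The formal submersion $\big((y,u),\id_E\oplus\Phi_1\big)$ is pulled back from $Y\x\operatorname{int}D_1$, which has dimension $q+1$. So this region also reduces to corank one.
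\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
We use induction on $k\geq3$. By Theorem \ref{thm:wrinkles} it suffices to treat a single wrinkle. By Lemma \ref{le:pos} we may take its function $g$ to be supported in a product neighborhood of $D$. Since $k\geq3$, two of the squares in $Q$ have the same sign. Proposition \ref{prop:round} with $j=2$ leaves us with the pullback to $S^1\x V$ of a formal submersion of corank $k-1$ on $V$. If $k=3$, we apply Proposition \ref{prop:circle}. If $k>3$, we apply the induction hypothesis on $V$.
\end{proof}

\section{Proof of Proposition \ref{prop:one} (Corank one)}\label{sec:one}

McDuff's theorem gives a presymplectic form in the right cohomology class and with the right plane field. It does not control the homotopy class of the $\Ga$-structure. We gain this control by making every local modification twice, with opposite orientations.

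\begin{proof}[Proof of Proposition \ref{prop:one}]\setcounter{claim}{0}
Let $(f,F)$ be the formal submersion and $V$ the manifold, which we may assume to be connected. After a homotopy, $V$ contains a compact box $P\x[0,1]$ near which $F=df$ and $f$ is the projection. Here $P\sub\R^q$ is a ball of some radius $\eps>0$.

Apply Theorem \ref{thm:wrinkles} to the complement of the box. The formal submersion is then holonomic except for finitely many wrinkles, whose images have diameter less than $\eps$. Put
\[h(y,z):=z^3+3(|y|^2-1)z,\qquad\mathbf w(y,z,x):=\big(y,\,h(y,z)+x^2\big).\]
Since $h$ is odd in $z$, the model with $-x^2$ is equivalent to $\mathbf w$. So the $i$-th wrinkle is given by embeddings $\phi_i$ and $\psi_i$, defined near $D$ and near $\mathbf w(D)$, such that $f\circ\phi_i=\psi_i\circ\mathbf w$.

\begin{claim}\label{claim:twin}
By a homotopy supported in the box we can create one more wrinkle for each $i$, given by a chart $\phi_i'$ near $D$, such that
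\[f\circ\phi_i'=c_i+\psi_i\circ\mathbf w\quad\text{for some }c_i\in\R^q,\]
and such that $\phi_i$ and $\phi_i'$ induce opposite orientations.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:twin}]
Choose a function $h_0$ that equals $h$ outside a compact set and satisfies $\dd_zh_0>0$. Choose a compactly supported function $\chi(x)$ that equals $1$ near $0$ and satisfies $|\chi'(x)|\max|h-h_0|<2|x|$ for $x\neq0$. On $\R^{q+1}$ put
\[u_0:=h_0+x^2,\qquad u_1:=u_0+\chi(x)(h-h_0).\]
Then $\dd_xu_1$ vanishes only for $x=0$, and $(y,u_1)=\mathbf w$ near $\{x=0\}$. By Lemma \ref{le:pos}, the submersion $(y,u_0)$ is homotopic to a formal submersion that is holonomic except for this one wrinkle.

The compact set $\mathbf w(D)$ is star-shaped. Hence there is an embedding $\kappa$ of $\R^q$ into an arbitrarily small neighborhood of $\mathbf w(D)$ that is the identity near $\mathbf w(D)$. We choose $\kappa$ and $c_i$ such that $c_i+\psi_i\kappa(\R^q)$ lies in the interior of $P$. Let $\eta_i:\R\to(0,1)$ be embeddings with disjoint images. Since $(y,z,x)\mapsto(y,u_0,x)$ is a diffeomorphism of $\R^{q+1}$, the formula
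\[\phi_i'(y,z,x):=\big(c_i+\psi_i\kappa(y,u_0),\ \eta_i(x)\big)\]
defines a chart in the box. The choice of $\eta_i$ gives it either orientation. In this chart $f=c_i+\psi_i\kappa(y,u_0)$, and we replace $u_0$ by $u_1$.
\end{proof}

We restrict all the charts $\phi_i,\phi_i'$ to one small open ball $O\supset D$. By Lemma \ref{le:pos} we may assume that the wrinkles are supported in $O$, and that $\phi_i^*F={\phi_i'}^*F$. Apply Theorem \ref{thm:McD} on $O$ to $\phi_i^*(f,F)$. Insert the result into $V$ twice, by means of $\phi_i$ and of $\phi_i'$. This is possible because translations preserve $\om_0$. We obtain a presymplectic form $\om$ on $V$, and a compactly supported homotopy of surjections $F_t:TV\to\R^q$ with $F_0=F$ and $F_1^*\om_0=\om$.

The map $F_1$ trivializes the normal bundle of $\om$. Thus $f$ and $(\om,F_1)$ are two framed $\Ga$-structures on $V$. They agree outside compact subsets of the balls $\phi_i(O)$ and $\phi_i'(O)$. By Theorem \ref{thm:Hae}(\ref{Hae:class}), their difference on each ball is an element of $\pi_{q+1}(B\overline\Ga)$. Base points play no role, since $B\overline\Ga$ is simply connected.

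The diffeomorphism $\phi_i'\circ\phi_i^{-1}$ preserves both framed structures and reverses orientation. The two elements belonging to the index $i$ are therefore opposite. Since $V$ is connected and oriented, the framed structures are joined by a compactly supported homotopy. Along this homotopy the normal bundle is identified with $\R^q$. Together with the surjections $F_t$ it is the required homotopy of formal presymplectic structures.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection*{The loop of functions}

\begin{proof}[Proof of Lemma \ref{le:loop}]
If $Q_t$ is a solution for $Q$, then $-Q_{-t}$ is a solution for $-Q$. So we may assume that $Q=|x'|^2+Q''(x'')$.

We first work on $\R^j$. Let $\theta_\tau$, $\tau\in[0,1]$, be an isotopy supported in the open unit ball, with $\theta_0=\id$ and $\theta_1(0)\neq0$. Choose a smooth radial function $p$ such that
\[p(0)>0,\qquad p<|\theta_1|^2\ \text{ for }|x'|<2,\qquad p=|x'|^2\ \text{ for }|x'|\geq2.\]
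For example, $p$ can start at the value $|\theta_1(0)|^2/2$, become negative very close to the origin, and stay negative up to radius $1$. Consider the three paths
\[(1-\tau)|x'|^2+\tau p,\qquad(1-\tau)p+\tau|\theta_1|^2,\qquad|\theta_{1-\tau}|^2.\]
We run through each of them on one third of $\R/\Z$. On each third, $\tau(t)$ is chosen flat at the endpoints and with positive derivative in between. This gives a smooth loop $p_t$. Let $I$ be the interior of the first third.

All critical points of $p_t$ lie in $\{|x'|<2\}$. On the first path $p_t$ is radial, and $\dd_tp_t(0)>0$ for $t\in I$. On the second path $\dd_tp_t\geq0$ everywhere. On the third path the only critical point is the zero of $\theta_{1-\tau}$, and $\dd_tp_t=0$ there.

Next choose a compactly supported function $\chi(x'')$ that equals $1$ near $0$ and varies so slowly that
\[|d\chi|\cdot\max\big|p_t-|x'|^2\big|<|dQ''|\quad\text{for }x''\neq0.\]
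(If $j=k$, put $\chi=1$.) The function
\[\widetilde Q_t(x):=Q(x)+\chi(x'')\big(p_t(x')-|x'|^2\big)\]
equals $Q$ outside a fixed ball. Its critical points are the points $(x',0)$ with $dp_t(x')=0$. It satisfies (\ref{loop:inv}). It satisfies (\ref{loop:pos}) with a weak inequality, which is strict when $t\in I$ and $x'=0$.

Let $b$ be a compactly supported radial function on $\R^k$ that equals $1$ on that ball. Let $\mu:\R/\Z\to\R$ satisfy $\mu'>0$ outside a compact subarc of $I$. For small $\eps>0$, the function $\widetilde Q_t+\eps\mu(t)b$ has the same critical points as $\widetilde Q_t$, and it satisfies (\ref{loop:inv}) and (\ref{loop:pos}). Finally, the rescaling $Q_t(x)\mapsto r^{-2}Q_t(rx)$ with large $r$ moves the support of $Q_t-Q$ into the unit ball.
\end{proof}

\subsection*{Results from the literature}

A \emph{framed} $\Ga$-structure is a $\Ga$-structure with a symplectic trivialization of its normal bundle.

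\begin{thm}[Haefliger \cite{H1,H2}]\label{thm:Hae}\
\begin{enumerate}[(i)]
\item\label{Hae:graph} Every $\Ga$-structure on a manifold is the pullback of a transversely symplectic foliation under a smooth map.
\item\label{Hae:class} Homotopy classes of framed $\Ga$-structures, absolute or relative, correspond to homotopy classes of maps into a space $B\overline\Ga$. This space is simply connected.
\end{enumerate}
\end{thm}

The last assertion can be seen as follows. By Haefliger's theorem for open manifolds, a loop in $B\overline\Ga$ is represented by a framed symplectic structure on $S^1\x\R^{q-1}$. A neighborhood of the circle has a symplectic immersion into $\R^q$ that induces the given framing up to homotopy. So the loop factors through $\R^q$.

\begin{thm}[Gromov \cite{Gr2}; see {\cite[Chapter 7]{EM3}}]\label{thm:local}
Let $\FF$ be a foliation of a manifold $M$, let $\phi:N\to M$ be smooth, and let $F:TN\to\phi^*(TM/T\FF)$ be fiberwise surjective. Suppose that $F$ is induced by $d\phi$ near a subcomplex $A$ of a triangulation of $N$. Let $P$ be a subcomplex of positive codimension. Then $(\phi,F)$ is homotopic to a pair for which $F$ is induced by $d\phi$ near $A\cup P$. The homotopy is stationary near $A$ and arbitrarily $C^0$-small in $\phi$.
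\end{thm}

\begin{thm}[Eliashberg--Mishachev {\cite[Theorem 1.5A]{EM1}}]\label{thm:wrinkles}
Every formal submersion $(f,F)$ is homotopic to one that is holonomic except for finitely many disjoint wrinkles. The new map can be chosen arbitrarily $C^0$-close to $f$, and the wrinkles arbitrarily small.
\end{thm}

The next result is the h-principle for special folded maps. It is obtained from Theorem \ref{thm:wrinkles} by a surgery of the cusps inside a neighborhood of each wrinkle.

\begin{thm}[Eliashberg--Galatius--Mishachev {\cite[Section 2 and Appendix A]{EGM}}]\label{thm:folds}
Let $(f,F)$ be a formal submersion of positive corank on $V$. Then there is a formal submersion $(f_1,F_1)$ that is holonomic except for finitely many disjoint double folds, with the following property. The pairs $(f,F\oplus\id)$ and $(f_1,F_1\oplus\id)$ are joined by a compactly supported homotopy of maps $V\to\R^q$ and fiberwise surjections $TV\oplus\R\to\R^q\oplus\R$.
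\end{thm}

\begin{thm}[McDuff \cite{McD}; see also \cite{EM3}]\label{thm:McD}
Let $(f,F)$ be a formal submersion of corank one. Then there is a compactly supported homotopy of fiberwise surjections $F_t$, with $F_0=F$, such that $F_1^*\om_0=f^*\om_0+d\alpha$ for a compactly supported one-form $\alpha$.
\end{thm}

This is the relative h-principle for the ample relation ``$f^*\om_0+d\alpha$ has maximal rank''. That h-principle gives a path of two-forms of maximal rank that starts at $F^*\om_0$. The path lifts to surjections $F_t$, because $F\mapsto F^*\om_0$ is a principal $\operatorname{Sp}(2m)$-bundle over the space of skew forms of rank $2m$.

\begin{thm}[Connes \cite{Co}; see also \cite{Ca}]\label{thm:Connes}
Let $\FF$ be an oriented two-dimensional foliation of a closed manifold, with an invariant transverse measure. If $e(T\FF)$ pairs positively with the associated foliation cycle, then some leaf is a sphere.
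\end{thm}

\begin{thm}[Gromov \cite{Gr2}; see {\cite[Theorem 12.1.1]{EM3}}]\label{thm:iso}
Let $(M',\Om')$ and $(M,\Om)$ be symplectic manifolds with $\dim M'\leq\dim M-2$. Let $N\sub M'$ be a compact submanifold of positive codimension. Let $\iota:M'\to M$ be an embedding such that $\iota^*[\Om]=[\Om']$, and such that $d\iota$ is homotopic through fiberwise injective maps to a fiberwise symplectic one. Then $\iota$ is isotopic to an embedding $\iota_1$ with $\iota_1^*\Om=\Om'$ near $N$.
\end{thm}

\end{document}
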